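\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\RH}{\mathsf{RH}}
\newcommand{\MB}{\mathcal M_{\mathrm B}}
\newcommand{\MdR}{\mathcal M_{\mathrm{dR}}}
\newcommand{\MH}{\mathcal M_{\mathrm H}}
\newcommand{\MHod}{\mathcal M_{\mathrm{Hod}}}
\newcommand{\Xx}{\mathcal X}
\newcommand{\Zz}{\mathcal Z}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Rr}{\mathcal R}
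\newcommand{\Oo}{\mathcal O}
\newcommand{\St}{\widetilde S}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}

\title[Algebraicity of monodromy invariant subvarieties]{Monodromy invariant subvarieties and the algebraic structure of the de Rham moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Riemann--Hilbert correspondence identifies the character variety of a curve with the de Rham moduli space analytically, but not algebraically. We prove that it nevertheless preserves the algebraicity of subvarieties invariant under the mapping class group, or under the monodromy of any algebraic family of curves, provided they are not swept out by curves along which all vanishing cycles have constant eigenvalues. The result holds in every rank, in every genus at least two, and for subvarieties of every dimension. For general families the proviso cannot be omitted. As a consequence, such subvarieties inherit the nonabelian Hodge filtration and meet the fibers of the Bia{\l}ynicki-Birula stratification in algebraic sets.
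\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact Riemann surface of genus $g\geq 2$ and $G$ a connected complex reductive group. Flat $G$-bundles on $X$ have two moduli spaces: the character variety $\MB$ and the de Rham moduli space $\MdR$. They are the same analytic space, but their algebraic structures differ. The nonabelian Hodge filtration, which is the $\C^*$-action on the space $\MHod$ of $\lambda$-connections, is algebraic for the de Rham structure \cite{SimHodge}. So are the fibers of its Bia{\l}ynicki-Birula stratification \cite{SimIter}, which Collier and Wentworth identified with their Higgs counterparts by means of the conformal limit \cite{CW}.

Subvarieties that are algebraic for both structures are rare, and they are the nonlinear analogues of sub-Hodge structures. In rank one they are exactly the translates of subtori defined by sub-Hodge structures of $H^1(X,\Q)$ \cite{SimRankOne}. In classical Hodge theory a basic source of sub-Hodge structures is monodromy: by Deligne's theorems, the isotypic components of a geometric local system are subvariations \cite{Del}. A similar principle is expected for the nonlinear action of monodromy on $\MB$, whose invariant subvarieties should be ``motivic'' in a suitable sense (see \cite[\S6.4]{Litt}, and compare \cite[\S1.10]{Lam}). A first requirement is that they be algebraic in $\MdR$.

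This paper establishes that requirement under one hypothesis on local monodromy. We obtain:
\begin{enumerate}
\item the de Rham algebraicity of all nondegenerate invariant subvarieties of $\MB$;
\item their compatibility with the Hodge filtration and with conformal limits;
\item an orbit closure which shows that the hypothesis cannot be dropped.
\end{enumerate}
We now state these precisely.

\subsection{Invariant subvarieties}
Let $\Xx\to S$ be a smooth projective family of connected curves of genus $g\geq2$ over a smooth connected quasiprojective variety. Write $\Sigma$ for a fiber, $\St$ for the universal cover of $S$, and $\Gamma=\pi_1(S)$. The group $\Gamma$ acts algebraically on $\MB=\Hom(\pi_1\Sigma,G)/\!/G$. Sending a local system to its flat bundle gives a holomorphic map
\[
\RH:\St\times\MB\longrightarrow\MdR(\Xx/S)
\]
to the relative de Rham moduli space. We call a $\Gamma$-invariant closed subvariety $Z\subset\MB$ \emph{de Rham algebraic} if
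\[
\Zz=\RH(\St\times Z)
\]
is Zariski closed. In that case $Z$ is an algebraic subvariety of $\MdR(X)$ for every curve $X$ of the family.

A simple closed curve $c\subset\Sigma$ is a \emph{vanishing cycle} if, after transport along some path in $S$, it is pinched to a node in the stable limit of an algebraic one parameter subfamily. Two points $\rho,\rho'\in\MB$ are \emph{isospectral} if every regular class function on $G$ takes the same value at $\rho(c)$ and $\rho'(c)$, for every vanishing cycle $c$. For $G=\GL_n$ this means that the two matrices have the same characteristic polynomial.

\begin{Definition}
An irreducible subvariety $Z\subset\MB$ is \emph{nondegenerate} if some point of $Z$ is isolated among the points of $Z$ isospectral to it.
\end{Definition}

By noetherianity, the isospectral classes are the fibers of a morphism on $\MB$. Thus $Z$ is nondegenerate exactly when this morphism is generically finite on $Z$. Otherwise $Z$ is swept out by isospectral curves.

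\begin{Theorem}[{\sc algebraicity}]\label{thm:main}
Every nondegenerate $\Gamma$-invariant irreducible closed subvariety of $\MB$ is de Rham algebraic.
\end{Theorem}

The principal case is a finite cover $S$ of the moduli space of curves with level three structure. The theorem then applies to subvarieties invariant under any finite index subgroup of the mapping class group, and all essential simple closed curves are vanishing cycles. For example, consider the representations for which every nonseparating simple closed curve has eigenvalue $1$. Each nondegenerate component of this locus is cut out by algebraic conditions on the connection, although the condition for a single curve is transcendental already in rank one.

\begin{Corollary}\label{cor:orbits}
\begin{enumerate}
\item If $\rho\in\MB$ is isolated in its isospectral class, then the Zariski closure of $\Gamma\cdot\rho$ is de Rham algebraic.
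\item Let $Z\subset \MB$ be closed, irreducible and invariant. Suppose $\C(Z)$ has no $\Gamma$-stable subfield of transcendence degree strictly between $0$ and $\dim Z$. Then either all points of $Z$ are isospectral, or $Z$ is de Rham algebraic.
\end{enumerate}
\end{Corollary}

\subsection{The Hodge filtration and conformal limits}
Take $G=\SL_n$ and fix a curve $X$ of the family. The morphism $\MHod\to\C$ has fiber $\MdR$ over $1$, and its fiber over $0$ is the Higgs moduli space $\MH$. For a fixed point $\mathsf v\in\MH$ of the $\C^*$-action, let $\mathrm W(\mathsf v)\subset\MHod$ be the set of points flowing to $\mathsf v$. Let $\mathrm W^0(\mathsf v)$ and $\mathrm W^1(\mathsf v)$ be its intersections with $\MH$ and $\MdR$. When $\mathsf v$ is stable, the conformal limit (with $\hbar=1$) is a biholomorphism $\mathrm W^0(\mathsf v)\to\mathrm W^1(\mathsf v)$ \cite[Theorem 1.1]{CW}.

\begin{Corollary}[{\sc Hodge filtration}]\label{cor:hodge}
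Let $Z$ be as in Theorem \ref{thm:main}, regarded as a subset of $\MdR$.
\begin{enumerate}
\item The closure of $\C^*\cdot Z$ in $\MHod$ is an algebraic subvariety, flat over $\C$. Its fiber in $\MH$ is nonempty, $\C^*$-invariant, and of pure dimension $\dim Z$.
\item Every intersection $Z\cap\mathrm W^1(\mathsf v)$ is algebraic. In particular, the opers with monodromy in $Z$ form an algebraic set, which is finite whenever it is discrete.
\item If $\mathsf v$ is stable, the Higgs bundles in $\mathrm W^0(\mathsf v)$ whose conformal limit lies in $Z$ form an algebraic set.
\end{enumerate}
\end{Corollary}

\subsection{The role of nondegeneracy}
For a constant family every subvariety is invariant, so some hypothesis is needed in Theorem \ref{thm:main}. It would not be enough to assume that $Z$ has a dense orbit.

\begin{Proposition}\label{prop:example}
There are a family of curves and a rank one local system whose orbit has irreducible Zariski closure that is not de Rham algebraic.
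\end{Proposition}

\begin{Remark}
We do not know whether nondegeneracy can be omitted for the full mapping class group. Nor do we prove that $Z$ is hyperk\"ahler or of geometric origin. Theorem \ref{thm:main} settles only the de Rham part of the expectation described above.
\end{Remark}

\subsection{Earlier work and the method}
The closest results concern the two extremes. Finite orbits correspond to algebraic isomonodromic deformations by Cousin \cite{Cou} and Cousin--Heu \cite{CH}, and Theorem \ref{thm:main} extends one direction of that correspondence to positive dimension. Zariski dense orbits were studied by Katzarkov--Pantev--Simpson \cite{KPS}. For the rank two dynamics attached to Painlev\'e VI see \cite{CL}, and for compact structure groups see \cite[\S6]{Fil}.

Our proof does not classify the subvarieties in question. We show that polynomials on $\MdR(\Xx/S)$ satisfy a Bernstein inequality on $\Zz$. That such an inequality forces algebraicity is Siegel's argument, as used by Andreotti--Grauert \cite{AG}; see also \cite{Sad,HL}. The inequality comes from holomorphic hulls in $\St\times Z$. Near a degenerate curve, the translates of a set of logarithmic size $r$ by powers of a Dehn twist have a hull of length $\kappa r$ along a twist flow, with $\kappa$ as large as we please. Nondegeneracy ensures that these flows point in all directions.

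The passage from Dehn twists to twist flows, and the duality between twists and eigenvalues, are ideas of Goldman \cite{Gol86,Gol97}. The combination of harmonic functions on the base with convexity in the fiber comes from work on the Serre problem for torus bundles \cite{CoL,Zaf}.

\section{Moduli spaces}

\subsection{The Riemann--Hilbert correspondence in families}
All varieties carry their reduced structure. We use the following results of Simpson \cite[\S\S6, 7, 9]{SimMod}. The coarse moduli space $\MdR(\Xx/S)$ is quasiprojective, is functorial in $G$, and commutes with base change. Moreover, $\RH$ induces an isomorphism of analytic spaces
\[
(\St\times\MB)/\Gamma\simeq\MdR(\Xx/S).
\]
We fix a locally closed embedding $\MdR(\Xx/S)\subset\mathbb P^M$.

Until Section \ref{sec:proofs}, $Z\subset\MB$ is a closed irreducible invariant subvariety of dimension $d$. Then $\Zz$ is a closed irreducible analytic subset of dimension $\dim S+d$.

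\subsection{Reductions and cusps}\label{sec:cusps}
A faithful representation $G\to\GL_n$ induces finite morphisms of character varieties and of adjoint quotients \cite{Vin}. Hence the image $Z'$ of a nondegenerate $Z$ is closed, invariant and nondegenerate. If $\Zz'$ is algebraic, so is $\Zz$, since it is an irreducible component of the preimage of $\Zz'$. We therefore assume $G=\GL_n$.

We may also replace $S$ by a connected finite \'etale cover. This changes neither the vanishing cycles nor the conclusion. After adding a level three structure, $S$ has a smooth projective compactification $\overline S$ with simple normal crossing boundary over which $\Xx$ extends to a stable curve \cite[2.24]{dJ}.

Around a boundary point choose a polydisc $U=\{|s_j|<2,\ 1\le j\le k\}$ with $U\cap S=\{s_1\cdots s_l\neq0\}$. After shrinking and rescaling, each node $\nu$ of the central fiber has a neighborhood in the total space of the form
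\[
xy=q_\nu:=\prod_{j\le l}s_j^{n_{\nu j}},\qquad |x|,|y|<2R,\qquad n_{\nu j}\geq0,
\]
where $|q_\nu|<R^2$. We call this a \emph{neck}, with \emph{collars} $|x|>R$ and $|y|>R$. We may assume that the complement of the sets $\{|x|,|y|\le R\}$ is a topologically trivial fibration over $U$.

On the universal cover $\widetilde U$ of $U\cap S$ we use coordinates
\[
t=(t_1,\dots,t_l,s_{l+1},\dots,s_k),\qquad s_j=e^{2\pi\ii t_j}\quad(j\le l),
\]
and we put $\log q_\nu=2\pi\ii\sum_j n_{\nu j}t_j$. A \emph{cusp} is such a chart together with a lift $\widetilde U\to\St$, which we suppress from the notation. It determines disjoint vanishing cycles $c_\nu\subset\Sigma$, oriented by $\arg x$. The cusp is \emph{simple} if $l=1$, and then every $n_\nu:=n_{\nu1}$ is positive.

Every vanishing cycle belongs to some cusp, by uniqueness of stable limits. Since each node has some $n_{\nu j}>0$, it also belongs to a simple cusp centered at a general point of a boundary divisor. Passing to a dense open subset of $S$ is surjective on fundamental groups, so it loses no vanishing cycles. It also suffices to prove algebraicity over such an open subset, because $\Zz$ is the closure of its restriction. We may therefore assume that $S$ is affine. Then $\St$, being a covering of a Stein manifold, is Stein.

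\subsection{Regluing and plumbing}
Fix a cusp. For a local system $V$ on $\Sigma$, let $V_\nu$ be its fiber at a point of $c_\nu$ and $m_\nu$ its monodromy along $c_\nu$. Given automorphisms $h=(h_\nu)$ of the $V_\nu$ commuting with the $m_\nu$, define $V[h]$ by cutting along the $c_\nu$ and identifying a vector $v$ on the $y$-side with $h_\nu v$ on the $x$-side. The holonomies of $V[h]$ are words in the holonomies of $V$ and the $h_\nu^{\pm1}$, so this is an algebraic operation on representations. We abbreviate
\[
h^{n_j}=(h_\nu^{n_{\nu j}})_\nu,\qquad q^A=(\exp(A_\nu\log q_\nu))_\nu .
\]

Choose $A_\nu$ with $e^{2\pi\ii A_\nu}=m_\nu$, and suppose $h_\nu$ commutes with $A_\nu$. On each neck take the trivial bundle with fiber $V_\nu$ and connection $d-A_\nu\,dx/x$. Glue it to the flat bundle $V$ over the two collars by
\begin{equation}\label{eq:glue}
v\mapsto x^{A_\nu}v\qquad\text{and}\qquad v\mapsto h_\nu y^{-A_\nu}v .
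\end{equation}
The marking of the fiber over $t$ joins the collars by $\log x+\log y=\log q_\nu$. Hence the resulting connection has monodromy $V[hq^{-A}]$. For $h=1$ the connection depends only on the image of $t$ in $U$, which gives the Picard--Lefschetz formula
\begin{equation}\label{eq:PL}
\RH(t+e_j,V)=\RH(t,V[m^{n_j}]),\qquad j\le l .
\end{equation}
Here $e_j$ is the $j$th coordinate vector. In particular, $V\mapsto V[m^{n_j}]$ preserves $Z$.

The next lemma is a form of the regularity of the nonabelian Gauss--Manin connection (cf.\ \cite[\S8]{SimHodge}).

\begin{Lemma}\label{lem:plumbing}
Let $V_p$ be a holomorphic family of local systems parametrized by a polydisc $O$. Let $B_\nu(p)$ be holomorphic families of endomorphisms commuting with $m_\nu(p)$, such that $e^{2\pi\ii NB_\nu}=m_\nu^N$ for some $N\ge1$. Let $U_N\to U$ be the polydisc with coordinates $\sigma_j=s_j^{1/N}$ for $j\le l$ and $\sigma_j=s_j$ for $j>l$. Then there is a holomorphic map $F:U_N\times O\to\C^{M+1}$, without zeros over $S$, such that
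\[
[F(\sigma,p)]=\RH(t,V_p[q^{-B}])\qquad\text{when }\sigma_j=e^{2\pi\ii t_j/N}\text{ for }j\le l.
\]
\end{Lemma}

\begin{proof}
By \eqref{eq:PL} the right hand side is a single valued holomorphic map on the part of $U_N\times O$ over $S$. We first show that it is meromorphic along the rest.

The automorphism $m_\nu e^{-2\pi\ii B_\nu}$ has order dividing $N$. Write it as $e^{2\pi\ii C_\nu}$, with $C_\nu$ semisimple and with eigenvalues $c\in\frac1N\Z\cap[0,1)$. Let $V_{\nu,c}$ be the eigenspaces, and set $A_\nu=B_\nu+C_\nu$. Each $q_\nu^c$ is a monomial in $\sigma$. On the neck over $U_N\times O$ consider the coherent sheaf
\[
\bigoplus_c V_{\nu,c}\otimes(x,q_\nu^c),
\]
where $(x,q_\nu^c)$ is the ideal sheaf with these generators. This equals $V_\nu\otimes\Oo$ over $S$ and on the $x$-collar. On the $y$-collar $x=q_\nu/y$, so it equals $q_\nu^{C_\nu}V_\nu\otimes\Oo$. The gluing \eqref{eq:glue} with $h=q^C$ therefore defines a coherent sheaf on the whole stable curve over $U_N\times O$. Over $S$ it is a flat bundle on each fiber, with monodromy $V_p[q^{C-A}]=V_p[q^{-B}]$. The relative connection is meromorphic along the boundary, since $dx/x=y\,dx/q_\nu$.

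Let $\Oo_0$ be the local ring at a point of $U_N\times O$. By relative GAGA \cite[Appendix C]{AT}, coherent sheaves on a projective $\Oo_0$-scheme are equivalent to germs of coherent analytic sheaves along its closed fiber. We apply this to our sheaf and to its connection, viewed as a splitting of the first jet sequence and multiplied by a power of $\sigma_1\cdots\sigma_l$. The result is an algebraic flat bundle over the fraction field of $\Oo_0$, and hence a point of $\MdR(\Xx/S)$ over that field. This proves meromorphy.

A meromorphic map from a polydisc to $\mathbb P^M$ is given by holomorphic functions with no common divisor. These have no common zero at a point where the map is holomorphic.
\end{proof}

\section{Twist deformations}

\subsection{Twists that preserve $Z$}
Let $\Rr\subset\Hom(\pi_1\Sigma,\GL_n)$ be an irreducible component of the preimage of $Z$ that dominates $Z$. Given finitely many cusps, we can choose a smooth irreducible affine variety $P$, \'etale over $\Rr$, with the following properties.
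\begin{itemize}
\item The induced map $\pi:P\to Z$ is smooth, with image in the smooth locus of $Z$.
\item For each curve $c_\nu$ of each cusp, the eigenvalues $\lambda_{\nu\alpha}$ of $m_\nu$ are regular functions on $P$, everywhere distinct, with constant multiplicities $r_{\nu\alpha}$.
\end{itemize}
Indeed, adjoin the eigenvalues to $\C(\Rr)$ and take a small affine model. We call $P$ an \emph{eigenvalue cover}, and write $V_p$ for the local system at $p\in P$.

Fix one of the cusps and let $J$ be its set of pairs $(\nu,\alpha)$. The torus $(\C^*)^J$ acts on the spaces $V_\nu$ by scalars on generalized eigenspaces. The Jordan decomposition reads $m=\lambda u$, with $\lambda:P\to(\C^*)^J$ and $u$ unipotent. Let $\T\subset(\C^*)^J$ be the smallest algebraic subgroup containing $\lambda(P)$, and put
\[
H_p=\T\cdot\exp(\C\log u(p)).
\]

\begin{Lemma}\label{lem:twist}
For $p\in P$ and $h_1,\dots,h_l\in H_p$, the class of $V_p[\prod_jh_j^{n_j}]$ lies in $Z$.
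\end{Lemma}

\begin{proof}
By \eqref{eq:PL} this holds when the $h_j$ are powers of $m(p)$. It therefore holds when they lie in the Zariski closure of the group generated by $m(p)$. If $\chi$ is a nontrivial character of $\T$, then $\chi\circ\lambda$ is not identically $1$. So for $p$ outside a countable union of proper subvarieties, $\lambda(p)$ generates a dense subgroup of $\T$, and the Zariski closure in question is $H_p$. The general case follows by continuity.
\end{proof}

\subsection{Twist flows}
Suppose now that the cusp is simple, and write $h^n=(h_\nu^{n_\nu})_\nu$. Let $\overline P$ be a smooth projective compactification of $P$. To each prime divisor $E\subset\overline P\setminus P$ attach the vector of pole orders
\[
\xi_E=-\operatorname{ord}_E\lambda\in\Z^J .
\]
A character that is trivial on $\T$ annihilates $\xi_E$, so $w^{\xi_E}\in\T$ for $w\in\C^*$.

\begin{Definition}
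The \emph{twist flow} attached to the cusp and to $E$ is the morphism
\[
\phi:P\times\C^*\to Z,\qquad \phi(p,w)=V_p[(w^{\xi_E})^n].
\]
It satisfies $\phi(p,1)=\pi(p)$. Its \emph{velocity} is $v(p)=\partial_w\phi(p,1)\in T_{\pi(p)}Z$.
\end{Definition}

\begin{Proposition}\label{prop:span}
Suppose $Z$ is nondegenerate. Then there are finitely many simple cusps, an eigenvalue cover $P$, and twist flows $\phi_1,\dots,\phi_d$ whose velocities form a basis of $T_{\pi(p)}Z$ for general $p\in P$.
\end{Proposition}

\begin{proof}
By nondegeneracy we may choose the cusps so that the forms $d\log\lambda_{\nu\alpha}$, taken over all of them, span a space of dimension $d$ at a general point of $P$. Let $\Omega$ be Goldman's $2$-form on $P$, given by cup product and trace on $H^1(\Sigma,\operatorname{End}V_p)$.

We claim that $\ker d\pi$ lies in the radical of $\Omega$ at a general point. After a dominant \'etale base change, the family $V_p$ has a filtration with irreducible quotients $W^i_p$. In an adapted frame, tangent cocycles are block upper triangular, and the trace pairing sees only their diagonal blocks. So $\Omega$ is the sum of the pullbacks of Goldman's forms under the maps $p\mapsto[W_p^i]$. These maps are locally constant on the fibers of $\pi$, which proves the claim.

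Fix a cusp. Each twist flow lifts to a morphism from $P\times\C^*$ to the representation variety. Its image is irreducible, lies over $Z$, and contains a dense subset of $\Rr$, so it lies in $\Rr$. Differentiating at $w=1$ gives a vector field $\tilde v_E$ on $P$ that lifts the velocity. Its cohomology class is Poincar\'e dual to the twisted cycle $\sum_\nu c_\nu\otimes n_\nu\xi_{E,\nu}$ \cite{Gol86}. Hence
\begin{equation}\label{eq:duality}
\pm\Omega(\tilde v_E,\cdot)=\sum_\nu n_\nu\Tr(\xi_{E,\nu}\,m_\nu^{-1}dm_\nu)=\langle\xi_E,d\log\lambda\rangle,
\end{equation}
where $\langle\xi,\xi'\rangle=\sum n_\nu r_{\nu\alpha}\xi_{\nu\alpha}\xi'_{\nu\alpha}$. There is only one overall sign, because the orientation of $c_\nu$ and the direction of regluing follow the same rule in every neck.

Let $\Xi\subset\Q^J$ be the span of the $\xi_E$. If a character $\chi$ annihilates $\Xi$, then $\chi\circ\lambda$ has no zeros or poles on $\overline P$, so it is constant. Thus $d\log\lambda$ takes values in $\Xi\otimes\C$. Since all $n_\nu$ are positive, $\langle\ ,\ \rangle$ is positive definite on $\Xi$, and hence nondegenerate on $\Xi\otimes\C$. It follows that the forms \eqref{eq:duality} have the same span as the $d\log\lambda_{\nu\alpha}$.

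Using all the cusps, we can therefore select $d$ flows for which the forms $\Omega(\tilde v,\cdot)$ are independent at a general point. By the claim, their velocities are independent too.
\end{proof}

\section{Holomorphic hulls}

\subsection{Preliminaries}
For a compact subset $A$ of a Stein space, let $\widehat A$ be the set where $|F|\le\sup_A|F|$ for all holomorphic functions $F$. It is compact, and holomorphic maps send hulls into hulls. By taking powers, a bound $|F|\le2\sup_A|F|$ for all $F$ already implies membership in $\widehat A$.

We use two classical facts. First, if $\varpi:Q\to\C^N$ is finite, $Q$ has pure dimension $N$, and $F$ is holomorphic on $Q$, then the maximum of $\log|F|$ over the fibers of $\varpi$ is plurisubharmonic. For smooth $Q$, so is the sum over the fibers, counted with multiplicity. Second, we use \emph{Hadamard convexity}: the maximum of a plurisubharmonic function over a product of balls with fixed centers is a convex function of the logarithms of the radii.

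Each affine variety $Q$ is given a closed embedding in a vector space. We set
\[
Q(r)=\{q\in Q:\|q\|\le e^r\},\qquad \A_r=\{w\in\C^*:e^{-r}\le|w|\le e^r\}.
\]
Throughout, $r$ is large and constants are independent of $r$. A morphism $Q\to Q'$ sends $Q(r)$ into $Q'(Cr)$. A family of sets $A_r$ is \emph{semialgebraic} if $\{(e^r,a):a\in A_r\}$ is a semialgebraic set. A positive semialgebraic function of $e^r$ lies between $e^{-Cr}$ and $e^{Cr}$ for some $C$ \cite[\S2.6]{BCR}.

\begin{Lemma}\label{lem:open}
Let $Z^0\subset Z$ be a dense Zariski open subset. There is a semialgebraic family of compact sets $A_r\subset Z^0$ with $Z(r)\subset\widehat{A_r}$.
\end{Lemma}

\begin{proof}
We may assume $d\geq1$. Choose a finite surjection $\varpi:Z\to\C^{d}$ and a nonzero polynomial $f(z',z_d)$ vanishing on $\varpi(Z\setminus Z^0)$. After a linear change of coordinates, $f$ is monic in $z_d$. For suitable integers $C<C'$, the set $\varpi(Z(r))$ lies in $\{\|z'\|\le e^{Cr},\ |z_d|\le e^{C'r}\}$, and $f$ has no zero on $\{\|z'\|\le e^{Cr},\ |z_d|=e^{C'r}\}$. Let $A_r$ be the preimage of the latter set, and apply the maximum principle in $z_d$ to the fiberwise maximum of $\log|F|$.
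\end{proof}

\subsection{Propagation of smallness}

\begin{Lemma}\label{lem:harnack}
Let $P$ be a smooth irreducible affine variety and $Y_r\subset P$ a semialgebraic family of compact sets with nonempty interior. Let $O\Subset\St$ be open and nonempty, and let $K\subset\St\times P$ be compact. There are a compact set $K'\supset K$ and constants $C,\eta>0$ such that the following holds for all large $r$ and all $L\ge0$. If $F$ is holomorphic on $\St\times P$, with
\[
|F|\le1\ \text{ on }K'\cup(O\times P(Cr)),\qquad |F|\le e^{-L}\ \text{ on }O\times Y_r,
\]
then $|F|\le e^{-\eta L}$ on $K$.
\end{Lemma}

\begin{proof}
Assume $L>0$ and put $\psi=L^{-1}\log|F|$. Choose a finite surjection $\varpi:P\to\C^N$, of degree $\delta$, and let $\psi'$ be the sum of $\psi$ over its fibers. By semialgebraicity, $\varpi(Y_r)$ contains a ball of radius $e^{-C_1r}$ whose center has norm at most $e^{C_1r}$. Choose $C$ so that the preimage of the concentric ball of radius $e^{3C_1r}$ lies in $P(Cr)$.

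For $s\in O$ we have $\psi'(s,\cdot)\le-1$ on the small ball and $\psi'(s,\cdot)\le0$ on the large one. Hadamard convexity gives $\psi'(s,\cdot)\le-1/4$ on the concentric ball of radius $e^{2C_1r}$, which contains the unit ball $\mathbb B$. So every point of $O\times\mathbb B$ has a preimage at which $\psi\le-1/(4\delta)$. Consequently the set
\begin{equation}\label{eq:volume}
\{\psi\le-1/(4\delta)\}\cap(O\times\varpi^{-1}\mathbb B)
\end{equation}
has volume bounded below, independently of $F$, $L$ and $r$.

Let $K'$ be the closure of a relatively compact domain containing $K$ and the closure of $O\times\varpi^{-1}\mathbb B$. On this domain the functions $\max(\psi,-1)$ are plurisubharmonic with values in $[-1,0]$, so they form a relatively compact family in $L^1$. Suppose their suprema over $K$ tended to $0$ along a convergent sequence. By Hartogs' lemma the limit would attain the value $0$ on $K$, and so would vanish identically. This contradicts the bound on the volume of \eqref{eq:volume}.
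\end{proof}

\subsection{Chains of flows}
Let $\phi_1,\dots,\phi_d$ be as in Proposition \ref{prop:span}, with $d\geq1$. For a compact set $P_0\subset P$ put
\[
\Ll(P_0,r)=\bigcup_a\phi_a(P_0\times\A_r).
\]
The following result says that long flow lines through a fixed compact set have a hull of comparable size in all directions.

\begin{Proposition}\label{prop:chains}
There are a compact set $P_0\subset P$ and a constant $C$ such that $Z(r)$ lies in the hull of $\Ll(P_0,Cr)$ for all large $r$.
\end{Proposition}

\begin{proof}
Call a family of sets $A_r\subset Z$ \emph{accessible} if, for some $P_0$ and $C$, it lies in the hull of $\Ll(P_0,Cr)$ for large $r$. Accessibility is preserved by finite unions, by taking hulls, and by multiplying $r$ by a constant.

A \emph{chain} is a smooth irreducible affine variety $Q$ with dominant morphisms $\sigma,\Psi:Q\to Z$ satisfying the following condition: there is a dense Zariski open set $Z^0\subset Z$ such that
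\[
\Psi(\sigma^{-1}(B)\cap Q(r))\quad\text{is accessible for every compact }B\subset Z^0.
\]
For example, $(P,\pi,\pi)$ is a chain, with $Z^0=\pi(P)$. A chain remains one after pullback by a dominant morphism from a smooth irreducible affine variety.

Choose a chain for which the image of $(\sigma,\Psi):Q\to Z\times Z$ has maximal dimension. Shrink $Q$ so that $\sigma$ and $\Psi$ are smooth, and then replace it by a component of $Q\times_{\Psi,Z,\pi}P$. We now have $\Psi=\pi\circ p$ for a dominant morphism $p:Q\to P$. For each $a$ define
\[
\sigma^+,\Psi^+:Q\times\C^*\to Z,\qquad \sigma^+(q,w)=\sigma(q),\quad\Psi^+(q,w)=\phi_a(p(q),w).
\]

\emph{Step 1. This is again a chain.} By Noether normalization over $\C(Z)$, we may shrink $Z^0$ to an affine open set over which there is a finite surjection
\[
(\sigma,\varpi):\sigma^{-1}(Z^0)\to Z^0\times\C^N.
\]
For compact $B\subset Z^0$ put $A_r(B)=\{\sigma\in B,\ \|\varpi\|\le e^r\}$. Each of the families $A_r(B)$ and $\sigma^{-1}(B)\cap Q(r)$ is contained in the other after multiplying $r$ by a constant. Enlarging $B$, we may assume that it is semialgebraic. Let $B'\subset Z^0$ be a compact semialgebraic neighborhood of $B$.

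Let $\zeta=(w-1)^2/w$. This is a finite map $\C^*\to\C$ which vanishes only at $w=1$. Since $\Psi$ is open, $\Psi(A_{2r}(B'))$ is a neighborhood of $\Psi(A_r(B))$. It therefore contains the image under $\Psi^+$ of $A_r(B)\times\{|\zeta|\le\epsilon\}$ for some $\epsilon>0$. By semialgebraicity we may take $\epsilon=e^{-C_1r}$. Thus the first of the two sets
\[
A_r(B)\times\{|\zeta|\le e^{-C_1r}\},\qquad A_0(B)\times\{|\zeta|\le e^{(C_1+2)r}\}
\]
has accessible image. So does the second, since its image lies in $\Ll(p(A_0(B)),(C_1+3)r)$.

For each $b\in B$, the map $(\varpi,\zeta):\sigma^{-1}(b)\times\C^*\to\C^N\times\C$ is finite, and its source is smooth of pure dimension $N+1$. By Hadamard convexity, the hull of the union of our two sets contains
\[
A_{r/2}(B)\times\{|\zeta|\le e^{r}\}.
\]
The image of this family is therefore accessible, which proves Step 1.

\emph{Step 2. The map $(\sigma,\Psi)$ is dominant.} By maximality, $(\sigma^+,\Psi^+)$ has no larger rank than the generic rank of $(\sigma,\Psi)$. Differentiating at $w=1$, we find that the image of $d(\sigma,\Psi)$ at a general point $q$ contains $(0,v_a(p(q)))$ for every $a$. These velocities span the tangent space of $Z$, and $\sigma$ is smooth. Hence $d(\sigma,\Psi)$ is surjective.

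\emph{Step 3. Conclusion.} For general $z_0\in Z^0$, the fiber $\sigma^{-1}(z_0)$ contains an affine open subset $Q_0\ne\emptyset$ on which $\Psi$ is smooth. The family $\Psi(Q_0(r))$ is accessible. Lemma \ref{lem:open} provides a semialgebraic family of compact sets $A_r\subset\Psi(Q_0)$ whose hulls contain $Z(r)$. Since $\Psi|_{Q_0}$ is open, $A_r\subset\Psi(Q_0(r'))$ for some finite $r'$. By semialgebraicity we may take $r'=Cr$. Hence $A_r$ is accessible, and so is $Z(r)$.
\end{proof}

\section{The Bernstein inequality}

\subsection{A criterion for algebraicity}
For a homogeneous polynomial $H$ on $\C^{M+1}$, let $\|H\|$ be the pullback by $\RH$ of the function $|H(z)|/\|z\|^{\deg H}$ on $\mathbb P^M$.

\begin{Definition}
A compact set $K\subset\St\times Z$ \emph{controls} a compact set $A$, written $A\prec K$, if there is a constant $C$ such that
\[
\sup_A\|H\|\le C^{\deg H}\sup_K\|H\|\qquad\text{for all }H.
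\]
\end{Definition}

This relation is transitive and is compatible with finite unions in $A$. It holds whenever $\RH(A)\subset\RH(K)$. The constant may depend on both sets; we will never need to estimate it.

\begin{Lemma}\label{lem:hull}
Every compact set $K\subset\St\times Z$ controls $\widehat K$.
\end{Lemma}

\begin{proof}
By Cartan's Theorem A, the bundle $\RH^*\Oo(-1)$ has finitely many sections $F_i:\St\times Z\to\C^{M+1}$ with no common zero on $\widehat K$. On $\widehat K$, the functions $\|H\|$ and $\max_i|H\circ F_i|$ agree up to a factor $C^{\pm\deg H}$. The $H\circ F_i$ are holomorphic, and the claim follows.
\end{proof}

\begin{Proposition}\label{prop:siegel}
If a nonempty compact subset of $\St\times Z$ controls a neighborhood of itself, then $Z$ is de Rham algebraic.
\end{Proposition}

\begin{proof}
Let $Z'\to Z$ be a resolution. We work on the connected manifold $\St\times Z'$, of dimension $N=\dim\Zz$. Let $K\subset\operatorname{int}K'$ be the preimages of the compact set and of its neighborhood. Choose finitely many closed coordinate balls in $K'$, near each of which $\RH$ lifts to $\C^{M+1}\setminus\{0\}$, such that the concentric balls of half the radius cover $K$.

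Suppose $H$ has degree $j$ and its pullback vanishes to order $\mu$ at all the centers. The Schwarz lemma and the hypothesis give
\[
\sup_K\|H\|\le2^{-\mu}C_1^j\sup_{K'}\|H\|\le2^{-\mu}C_2^j\sup_K\|H\|.
\]
If $\mu>j\log_2C_2$, then $H$ vanishes on $K$, hence on $K'$, and hence on $\Zz$. Vanishing to this order imposes $O(j^N)$ linear conditions. So the Hilbert function of the Zariski closure of $\Zz$ in $\mathbb P^M$ is $O(j^N)$.

The Zariski closure of $\Zz$ in $\MdR(\Xx/S)$ is therefore an irreducible variety of dimension at most $N$. It is also irreducible as an analytic space, and it contains the closed analytic subset $\Zz$ of dimension $N$. The two coincide.
\end{proof}

\subsection{Control along the base}

\begin{Proposition}\label{prop:base}
There is a compact set $D\subset\St$ such that every compact subset of $\St\times Z$ is controlled by $D\times Z(r)$ for all sufficiently large $r$.
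\end{Proposition}

\begin{proof}
Cover $\overline S\setminus S$ by the open unit polydiscs of finitely many charts as in Section \ref{sec:cusps}. Choose $D$ so that the interior of its image in $S$ contains the complement of these polydiscs, and also their distinguished boundaries $\{|s_1|=\dots=|s_k|=1\}$. The map $D\times Z\to\Zz$ is proper. So every compact subset of $\Zz$ over the image of $D$ lies in $\RH(D\times Z(r))$ for large $r$.

It remains to control $O\times Z(r')$ for each $r'$, where $O$ is a small closed polydisc in a cusp, lying over one of the open unit polydiscs. Let $P$ be an eigenvalue cover for this cusp. By Lemmas \ref{lem:open} and \ref{lem:hull}, it suffices to control $O\times A$ for compact $A\subset\pi(P)$. Since $\pi$ is open, we may take $A=\pi(O')$ for a small closed polydisc $O'\subset P$.

Let $N$ be the number of components of $\T$. Near $O'$ choose a holomorphic map $b$ to the Lie algebra of $\T$ with $e^{2\pi\ii Nb}=\lambda^N$, and set $B=b+\frac1{2\pi\ii}\log u$. Then $e^{2\pi\ii NB}=m^N$ and $\exp(\C B(p))\subset H_p$. By Lemma \ref{lem:twist}, the map
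\[
(t,t',p)\longmapsto\RH\big(t,V_p[q(t')^{B}q(t)^{-B}]\big)
\]
takes values in $\Zz$. Apply Lemma \ref{lem:plumbing} to the family $V_p[q(t')^B]$, with parameters $(t',p)$ near $O\times O'$. It represents this map by a holomorphic $F(\sigma,t',p)$. For each homogeneous $H$, the maximum principle gives
\[
|H(F(\sigma(t'),t',p))|\le\max_{|\sigma_1|=\dots=|\sigma_k|=1}|H(F(\sigma,t',p))|.
\]
For $(t',p)\in O\times O'$, the arguments on both sides range over compact sets on which $F$ does not vanish. On the left, $F$ represents $\RH(t',\pi(p))$. On the right, it represents points of a compact subset of $\Zz$ over the image of $D$. This is the required control.
\end{proof}

\subsection{Control along a twist flow}
We come to the main estimate. Proposition \ref{prop:base} remains true if $D$ is enlarged. For each of the finitely many simple cusps under consideration, we arrange that $D$ contains
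\[
\{0\le\operatorname{Re}t_1\le1,\quad 0\le\operatorname{Im}t_1\le2,\quad |s_2|,\dots,|s_k|\le1\}.
\]

\begin{Proposition}\label{prop:cusp}
Let $\phi$ be a twist flow. There are a nonempty open set $O\subset D$, a semialgebraic family of compact sets $Y_r\subset P$ with nonempty interior, and a constant $C_0$ with the following property. For every $\kappa>0$, and all $r$ sufficiently large in terms of $\kappa$,
\[
\overline O\times\phi(Y_r\times\A_{\kappa r})\prec D\times Z(C_0r).
\]
\end{Proposition}

The essential point is that $C_0$ does not depend on $\kappa$.

\begin{proof}
Let $E$ be the divisor defining $\phi$, and write $\xi=\xi_E$. At a general point of $E$ take algebraic local coordinates $(z,z')$ with $E=\{z=0\}$. Rescale them so that they are defined on the polydisc of radius $2$. Write $p(z,z')\in P$ for the point with these coordinates when $z\ne0$. Then
\[
\lambda=z^{-\xi}b(z,z'),
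\]
where $b$ is a holomorphic map from the whole polydisc to $(\C^*)^J$. Set
\[
Y_r=\{p(z,z'):e^{-2r}\le|z|\le e^{-r},\ |z'_i|\le1\}.
\]
We write $t$ for $t_1$ and put $s'=(s_2,\dots,s_k)$. Let
\[
O_1=\{0<\operatorname{Re}t<1,\ 1<\operatorname{Im}t<2\},
\]
and let $O$ be the image in $\St$ of $O_1\times\{|s'_i|<1\}$.

For $\operatorname{Im}t\ge0$ and $x=(x_1,x_2)\in[0,\infty)\times\mathbb R$, let $\mathsf T(t,x)\subset\St\times Z$ be the set of points
\[
\big((t,s'),\phi(p(z,z'),w)\big),\qquad |z|=e^{-x_1},\quad|w|=e^{x_2},\quad|s'_i|,|z'_i|\le1 .
\]
Given $\Lambda>3$, let $K$ be the compact union of the following sets:
\begin{enumerate}
\item[(a)] $\mathsf T(t,(x_1,-tx_1))$, for real $t\in[-\Lambda,\Lambda]$ and $0\le x_1\le3r$;
\item[(b)] $\mathsf T(t,0)$, for $|t|=\Lambda$ and $\operatorname{Im}t\ge0$;
\item[(c)] $\mathsf T(t,(x_1,0))$, for $t\in\overline O_1$ and $0\le x_1\le3r$.
\end{enumerate}

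\emph{Step 1. There is $C_0$, independent of $\Lambda$, such that $K\prec D\times Z(C_0r)$ for $r$ large in terms of $\Lambda$.}

The coordinates of $P$ have poles of finite order along $E$, so all points $p(z,z')$ that occur lie in $P(Cr)$. Hence the sets (c) lie in $D\times Z(C_0r)$ for suitable $C_0$. The sets (b) do not depend on $r$, and Proposition \ref{prop:base} applies to them.

For (a), put $j=\lfloor t\rfloor$. Omitting $s'$, formula \eqref{eq:PL} gives
\[
\RH(t,\phi(p,w))=\RH\big(t-j,V_p[(hu^j)^n]\big),\qquad h=w^\xi\lambda^j=(wz^{-j})^\xi b^j .
\]
Here $\log|wz^{-j}|=(j-t)x_1$ lies in $[-3r,0]$. For $r\ge\Lambda$ we have $|j|\le 2r$, so the entries of $h^{\pm1}$ are at most $e^{Cr}$, with $C$ independent of $\Lambda$. The map $(p,h,j)\mapsto V_p[(hu^j)^n]$ is a morphism $P\times(\C^*)^J\times\C\to\MB$, because $u$ is unipotent. The displayed point therefore lies in $\RH(D\times Z(C_0r))$, with $C_0$ independent of $\Lambda$.

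\emph{Step 2. If $\Lambda$ is large in terms of $\kappa$, then $\overline O\times\phi(Y_r\times\A_{\kappa r})\subset\widehat K$.}

Let $F$ be holomorphic on $\St\times Z$ with $|F|\le1$ on $K$, and put
\[
\psi(t,x)=\log\max_{\mathsf T(t,x)}|F| .
\]
As the logarithm of a maximum over tori, $\psi$ is convex in $x$. Let $\mathbb H_\Lambda=\{|t|<\Lambda,\ \operatorname{Im}t>0\}$. Suppose $x(t)$ is harmonic on $\mathbb H_\Lambda$ and continuous on its closure, with $x_1\ge0$. Then $\psi(t,x(t))$ is subharmonic, and continuous on the closure with values in $[-\infty,\infty)$. To see this, choose holomorphic functions $z(t)$ and $w(t)$ of moduli $e^{-x_1(t)}$ and $e^{x_2(t)}$. Then $\psi(t,x(t))$ is the maximum of $\log|F|$ along a compact family of holomorphic maps, obtained by rotating $z(t)$ and $w(t)$ and varying $s'$ and $z'$.

Take a continuous function $f:\partial\mathbb H_\Lambda\to[0,1]$ equal to $1$ on $[1,\Lambda-1]$ and to $0$ outside $(0,\Lambda)$. Let $f_1$ and $f_2$ be the harmonic functions with boundary values $f(t)$ and $tf(t)$. Then $0\le f_1\le1$. As $\Lambda\to\infty$, harmonic measure on $\mathbb H_\Lambda$ increases on each real interval to that of the upper half plane. Since
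\[
\int_1^\infty\frac{t\,dt}{1+t^2}=\infty,
\]
the functions $f_2$ tend to infinity uniformly on compact subsets of the upper half plane. Fix $\Lambda$ so that $f_2(t)\ge\kappa$ and $f_2(-\bar t\,)\ge\kappa$ for $t\in\overline O_1$. Define
\[
x^-(t)=3r\big(f_1(t),-f_2(t)\big),\qquad x^+(t)=3r\big(f_1(-\bar t\,),f_2(-\bar t\,)\big).
\]
For $t\in\partial\mathbb H_\Lambda$, the sets $\mathsf T(t,x^\pm(t))$ are of type (a) or (b). The maximum principle gives $\psi(t,x^\pm(t))\le0$ throughout $\mathbb H_\Lambda$.

Now fix $t\in\overline O_1$. By (c), the convex set $\{x:\psi(t,x)\le0\}$ contains the segment $[0,3r]\times\{0\}$. It also contains the points $x^\pm(t)$, which satisfy $0\le x_1^\pm\le3r$ and $\pm x_2^\pm\ge3\kappa r$. It therefore contains the rectangle $[r,2r]\times[-\kappa r,\kappa r]$. This proves Step 2.

The proposition follows from the two steps and Lemma \ref{lem:hull}.
\end{proof}

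\subsection{Proofs}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Make the reductions of Section \ref{sec:cusps}. If $d=0$, the theorem follows from Propositions \ref{prop:base} and \ref{prop:siegel}. Otherwise choose the following, in order:
\begin{itemize}
\item twist flows $\phi_1,\dots,\phi_d$ as in Proposition \ref{prop:span};
\item a compact set $D$ as in the previous subsection, and a compact neighborhood $D'$ of $D$;
\item a compact set $P_0$ and a constant $C_2$ as in Proposition \ref{prop:chains}.
\end{itemize}

Fix $a$, and let $O$ and $Y_r$ be given by Proposition \ref{prop:cusp} for $\phi_a$. Lemma \ref{lem:harnack}, with $K=D'\times P_0$, yields $K'$, $C$ and $\eta$. For $\kappa>0$ consider the compact subset
\[
X_r=\Big(\big(K'\cup(\overline O\times P(Cr))\big)\times\{|w|=1\}\Big)\cup\big(\overline O\times Y_r\times\A_{\kappa r}\big)
\]
of $\St\times P\times\C^*$. By Propositions \ref{prop:base} and \ref{prop:cusp}, there is a constant $C_1$, independent of $\kappa$, such that
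\begin{equation}\label{eq:X}
(\mathrm{id}\times\phi_a)(X_r)\prec D\times Z(C_1r)
\end{equation}
for all $r$ large in terms of $\kappa$.

Let $F=\sum_{j\in\Z}F_jw^j$ be holomorphic on $\St\times P\times\C^*$, with $|F|\le1$ on $X_r$. Cauchy's estimates show that $F_j$ satisfies the hypotheses of Lemma \ref{lem:harnack} with $L=|j|\kappa r$. Hence $|F_j|\le e^{-\eta|j|\kappa r}$ on $D'\times P_0$. For large $r$ it follows that
\[
|F|\le\sum_{j\in\Z}e^{-\eta|j|\kappa r/2}\le2\qquad\text{on }D'\times P_0\times\A_{\eta\kappa r/2}.
\]
So this set lies in the hull of $X_r$.

We may take $\eta$ and $C_1$ to be the same for all $a$. By \eqref{eq:X} and Lemma \ref{lem:hull},
\[
D'\times\Ll(P_0,\eta\kappa r/2)\prec D\times Z(C_1r).
\]
Now set $\kappa=4C_1C_2/\eta$ and fix a sufficiently large $r$. Proposition \ref{prop:chains} and Lemma \ref{lem:hull} give
\[
D'\times Z(2C_1r)\prec D\times Z(C_1r).
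\]
The set on the left is a neighborhood of the set on the right, and Proposition \ref{prop:siegel} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:orbits}]
The set of vanishing cycles is $\Gamma$-invariant. In (1), every irreducible component of the orbit closure contains a translate of $\rho$, so it is nondegenerate. The components are preserved by a finite index subgroup of $\Gamma$, and we apply Theorem \ref{thm:main} on the corresponding cover of $S$. In (2), the class functions of vanishing cycles generate a $\Gamma$-stable subfield of $\C(Z)$. Its transcendence degree is $0$ or $\dim Z$, and in the second case $Z$ is nondegenerate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hodge}]
By Theorem \ref{thm:main}, $\C^*\cdot Z\simeq\C^*\times Z$ is an irreducible locally closed subvariety of $\MHod$. Its closure is therefore an irreducible subvariety dominating $\C$, and hence is flat over $\C$. The fiber over $0$ is nonempty because $\C^*$-limits exist \cite{SimHodge}. This proves (1).

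The sets $\mathrm W^1(\mathsf v)$ are Zariski locally closed, and finitely many of them make up the space of opers \cite{SimIter,CW}. This gives (2).

For (3), by \cite[Theorem 1.4 and Corollary 1.6]{CW} the conformal limit is the restriction to $\lambda=1$ of a biholomorphism $\mathrm W^0(\mathsf v)\times\C\to\mathrm W(\mathsf v)$. In the slice coordinates $(\beta,\varphi)$ at $\mathsf v=(\bar\partial_E,\Phi)$, this map is
\[
(\beta,\varphi,\lambda)\longmapsto(\lambda,\ \bar\partial_E+\lambda\Phi^*+\beta,\ \lambda\partial_E+\Phi+\varphi).
\]
Conjugating by the grading of $\mathsf v$ shows that it is $\C^*$-equivariant. By Bia{\l}ynicki-Birula theory, both sides are affine spaces on which $\C^*$ acts linearly with positive weights. An equivariant holomorphic map between such spaces is polynomial, so (3) follows from (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:example}]
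Faltings \cite[\S5]{Fal} constructed an abelian scheme $\mathcal A\to S$ with no isotrivial factor, whose local system $\mathbb V$ of rational first cohomology has an endomorphism that does not preserve the Hodge decomposition. The graph $\mathbb W\subset\mathbb V\oplus\mathbb V$ of this endomorphism is a local subsystem, but not a sub-Hodge structure.

After shrinking $S$, choose a smooth family of complete intersection curves in $\mathcal A\times_S\mathcal A$. The Lefschetz theorem embeds $\mathbb V\oplus\mathbb V$ in $H^1(\Sigma,\Q)$. Then $\mathbb W$ defines an invariant subtorus $Z\subset H^1(\Sigma,\C^*)=\MB$. Since $\mathcal A$ has no isotrivial factor, no nontrivial character of $Z$ has finite orbit. So $\Gamma$ acts ergodically on the maximal compact subgroup of $Z$, and $Z$ is the Zariski closure of an orbit.

Suppose $Z$ were algebraic in $\MdR(X)$, which is an extension of $\operatorname{Pic}^0(X)$ by a vector group. Then $Z$ would be an extension of an abelian subvariety $A\subset\operatorname{Pic}^0(X)$ by a vector group. This would give $\mathbb W=H_1(Z,\Q)=H_1(A,\Q)$ inside $H_1(\operatorname{Pic}^0(X),\Q)=H^1(X,\Q)$. Thus $\mathbb W$ would be a sub-Hodge structure, a contradiction.
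\end{proof}

\end{document}
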